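\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,amsfonts}
\usepackage{hyperref}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\X{{\mathbb X}}
\def\Y{{\mathbb Y}}
\def\Z{{\mathbb Z}}
\def\Sb{{\mathbb S}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\Cc{\mathcal{C}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\Hc{\mathcal{H}}
\def\LF{\mathcal{L}}
\def\N{\mathcal{N}}
\def\Pc{\mathcal{P}}
\def\Q{\mathcal{Q}}
\def\Rc{\mathcal{R}}
\def\T{\mathcal{T}}
\def\U{\mathcal{U}}
\def\eps{\varepsilon}
\def\ot{\otimes}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{Rem}[theo]{Remark}

\title{Free complements of sums and products of free random variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

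\begin{document}
\begin{abstract}
The free Bernstein and Lukacs theorems determine the laws of free random variables $\X,\Y$ for which a prescribed statistic is free from $\X+\Y$. We prove that such a statistic exists for all laws without atoms, with no assumption on moments or densities: there is a semicircular element which is free from $\X+\Y$ and which together with $\X+\Y$ generates $W^*(\X,\Y)$. More generally, $W^*(\X+\Y)$ is freely complemented in every free product $\A_1*\A_2$ such that $\X$ and $\Y$ are affiliated with $\A_1$ and $\A_2$. In particular, all the weighted radial subalgebras which Boutonnet and Popa proposed as candidates for having no free complement are freely complemented. These results, and their analogue for products of bounded invertible variables, follow from a noncommutative submersion theorem.
\end{abstract}
\maketitle

\section{Introduction}

Many characterization theorems in free probability describe the position of two free random variables $\X,\Y$ relative to their sum or product. Nica \cite{Nica} characterized the semicircle law by freeness of $\X+\Y$ and $\X-\Y$. Freeness of $\X+\Y$ and $(\X+\Y)^{-1/2}\X(\X+\Y)^{-1/2}$ characterizes free Poisson laws, by the work of Bo\.zejko and Bryc \cite{BoBr} and Szpojankowski \cite{Szp}, and a dual result for products is proved in \cite{SzWes}. Ejsmont, Franz and Szpojankowski \cite{EFS} derived regression versions of such theorems from subordination and extended them to unbounded variables. Subordination computes the first conditional moments for arbitrary laws. The Bernstein and Lukacs properties give much more, but for very special laws: they express the pair $(\X,\Y)$ as a function of $\X+\Y$ and of a variable free from $\X+\Y$.

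It is natural to ask whether these laws are singled out by the existence of a second statistic, or only by the formula chosen for it. For independent classical variables $X,Y$ with densities the answer is elementary, because the conditional distribution function of $X$ given $X+Y$, evaluated at $X$, is independent of $X+Y$ (see \cite{Ros}). No such construction is available in free probability. The question is whether $W^*(\X+\Y)$ is \emph{freely complemented}, that is, whether it is a factor in a free product decomposition of the ambient algebra. This is a strong property; for a diffuse abelian subalgebra it implies maximal amenability \cite{Popa}.

We prove that a second statistic exists whenever the laws of $\X$ and $\Y$ have no atoms. The laws may be singular and need not have any moments. It follows that the inclusion $W^*(\X+\Y)\subset W^*(\X,\Y)$ is the same for all such laws. The ambient algebra may also be an arbitrary free product $\A_1*\A_2$ of diffuse algebras, and then atoms are allowed up to a sharp threshold. The same holds for $\X^{1/2}\Y\X^{1/2}$ with bounded invertible $\X,\Y$, and for every self-adjoint polynomial whose derivative is surjective in a suitable sense.

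The closest earlier results are the following. Jekel's conditional transport \cite{Jek} gives a free complement of $\X+\Y$ in $W^*(\X,\Y)$ for free Gibbs laws with uniformly convex and semiconcave potentials. Boutonnet and Popa \cite{BP} proved that weighted sums of semicircular elements $s_j\in\A_j$ generate maximal amenable subalgebras of $*_j\A_j$. They proposed these subalgebras as candidates for not being freely complemented when the $\A_j$ are much larger than $W^*(s_j)$, and the question is also listed as open in \cite{BDH}. Corollary \ref{cor:BP} answers it in all cases, including the non-separable ones. Shlyakhtenko \cite{ShF} recently found a free complement of the commutator of the generators of $L(\mathbb F_2)$, using automorphisms specific to that word.

Our proof has two parts. In the first we adjoin a copy of $L(\mathbb F_\infty)$. We show that conjugation by a free unitary which is block diagonal with respect to a fine spectral partition of $\X+\Y$ can be approximated by automorphisms fixing $\X+\Y$ exactly, and we obtain a free complement by refining the partition. In the second part we remove $L(\mathbb F_\infty)$ without moving $\X+\Y$. This part adapts OpenAI's proof of the isomorphism of the free group factors \cite{OAI}. The idea of moving a long word by a small perturbation of its letters is taken from there, and the passage to the limit is a version of Shlyakhtenko's automorphism approximation property \cite{ShS}. What we add in this part is the correction which keeps $\X+\Y$ fixed. Both parts use the flows of Voiculescu \cite{VCyc} and Shlyakhtenko \cite{Sh09,ShS}, which we extend to non-polynomial coefficients. No theorem of \cite{OAI,ShF,ShS} is assumed.

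Section 2 contains the preliminary material on free products, derivations and flows. In Section 3 we first formulate all the results and then give their proofs.

\section{Prerequisites on free products and derivations}

\subsection{Free probability}

A tracial probability space is a von Neumann algebra $\A$ with a faithful normal tracial state $\tau$. We do not assume separability. Subalgebras are unital, and all embeddings and isomorphisms preserve the trace. The operators affiliated with $\A$ form a $*$-algebra, whose self-adjoint part is denoted by $\widetilde\A_{sa}$ (see \cite{BV}). We write $\LF$ for $L(\mathbb F_\infty)$, viewed as the algebra generated by a free sequence $z_1,z_2,\dots$ of standard semicircular elements. For general background we refer to \cite{NS}.

We often use the following consequence of the Kaplansky density theorem.
\begin{itemize}
\item[(E)] Let $\pi_n,\pi_n'$ be embeddings of $\N$ into a tracial probability space. If $\|\pi_n(y)-\pi'_n(y)\|_2\to0$ for all $y$ in a generating set, then this holds for all $y\in\N$. If $\pi_n(y)$ converges in $L^2$ for all $y$ in a generating set, then $\pi_n$ converges pointwise in $L^2$ to an embedding.
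\end{itemize}

A \emph{partition algebra} is the span $\D$ of $n$ orthogonal projections $p_1,\dots,p_n$ of trace $1/n$. Let $\D\subset\Pc$. A unitary $v$ is called \emph{$\D$-Haar over $\Pc$} if it commutes with $\D$, if $\tau(v^k|\D)=0$ for $k\ne0$, and if $W^*(\D,v)$ and $\Pc$ are free over $\D$. These conditions determine $W^*(\Pc,v)$ up to an isomorphism fixing $\Pc$ and $v$. We recall three standard facts.
\begin{itemize}
\item[(H1)] If $v$ is $\D$-Haar over $\Pc$ and $b\in\Pc$ is a unitary commuting with $\D$, then $v^*$, $bv$ and $vb$ are $\D$-Haar over $\Pc$.
\item[(H2)] If $v$ is $\D$-Haar over $\Pc$, then $\Pc$ and $v\Pc v^*$ are free over $\D$.
\item[(H3)] In $\Pc*\LF$ put $d_j=\sum_lp_lz_jp_l$ and $o_j=z_j-d_j$. Then $\Pc$ and all the algebras $W^*(\D,d_j)$, $W^*(\D,o_j)$ are free over $\D$, and $\sqrt n\,d_jp_l$ is standard semicircular in the corner defined by $p_l$.
\end{itemize}
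The first two are checked on alternating words. The third holds because the $d_j$ and $o_j$ form a $\Pc$-valued semicircular system with diagonal covariance, given by $x\mapsto\tau(x|\D)/n$ and $x\mapsto\tau(x)-\tau(x|\D)/n$ respectively (see \cite{Sh99}).

A \emph{Haar map} is an isomorphism $g$ of measure spaces from $[-2,2]$ with the semicircle law onto the unit circle with Haar measure. By (H3), $g(\sqrt n\,d_1)$ is $\D$-Haar over $\Pc$, and it generates the same algebra as $d_1$. For each $\eps>0$ there are $T>0$ and a Haar map $g$ such that
\begin{equation}\label{eq:haar}
\|g(z)-e^{iTz}\|_2<\eps\qquad\text{for a standard semicircular }z.
\end{equation}
Indeed, the law of $e^{iTz}$ tends to Haar measure as $T\to\infty$. Divide the circle into many equal arcs, modify their preimages on a set of small measure so that they have equal measures, and map each modified preimage isomorphically onto its arc.

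\begin{lemm}\label{lem:ext}
Let $\D\subset\E$ be partition algebras, $n=\dim\D$, and let $\Pc=\B*_\E\Cc$. In $\Pc*\LF$ put $w=g(\sqrt n\,d_1)$, where $g$ is a Haar map, and let $\Pc'=W^*(\B,w\Cc w^*)$. Then $\B$ and $w\Cc w^*$ are free over $\D$, and $\Pc*\LF=\Pc'*\LF'$ for a subalgebra $\LF'\cong\LF$.
\end{lemm}
\begin{proof}
The first assertion is (H2). By (H3), the elements $o_j+d_{j+1}$, $j\ge1$, form a free semicircular sequence which is free from $W^*(\Pc,d_1)$. Hence
\begin{equation}\label{eq:shift}
\Pc*\LF=W^*(\Pc,w)*\LF'',\qquad\LF''\cong\LF .
\end{equation}
We will show that $W^*(\Pc,w)=W^*(\Pc',v)$, where $v$ is $\E$-Haar over $\Pc'$. Then \eqref{eq:shift}, applied to $\E\subset\Pc'$ and read from right to left, finishes the proof.

Let $e$ be a minimal projection of $\E$ and let $p\geq e$ be minimal in $\D$. The projections $e$ and $wew^*$ have equal traces and are free in $p\Pc'p$, so they are equivalent in $\Pc'$. Summing the corresponding partial isometries, we get a unitary $u\in\Pc'$ such that $v=u^*w$ commutes with $\E$. Clearly $W^*(\Pc',v)=W^*(\Pc,w)$.

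Adjoin a unitary $v'$ which is $\E$-Haar over $W^*(\Pc,w)$. The resulting algebra is the free product of $W^*(\Pc,w)$ and $W^*(\Pc,v')$ over $\Pc$, so $w$ is $\D$-Haar over $W^*(\Pc,v')$. By (H1), so is $wv'$. By (H2), $\B$ and $v'^*\Cc v'$ are free over $\E$. Therefore there is an embedding of $W^*(\Pc,w)$ given by
$$b\mapsto b\quad(b\in\B),\qquad c\mapsto v'^*cv'\quad(c\in\Cc),\qquad w\mapsto wv'.$$
It fixes $\Pc'$ pointwise and sends $v$ to $vv'$. The latter is $\E$-Haar over $\Pc'$ by (H1), and hence so is $v$.
\end{proof}

\subsection{Analytical tools}

From now on $\A=\A_1*\A_2$, and $\A_0$ is the $*$-algebra generated by $\A_1$ and $\A_2$. A reduced word is a product of centered elements taken alternately from $\A_1$ and $\A_2$. We have $L^2(\A)=\bigoplus_{k\geq0}\Hc_k$, where $\Hc_k$ is the closed span of the reduced words with $k$ letters. Let $N$ be the operator equal to $k$ on $\Hc_k$.

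In $\A\overline\ot\A^{op}$ we have $(a\ot b)(c\ot d)=ac\ot db$. We put
$$(a\ot b)\#x=axb,\qquad(a\ot b)^\dagger=b^*\ot a^* .$$
The map $\dagger$ is antilinear, multiplicative and isometric in every $L^p$ norm. A tensor, or a pair of tensors, is \emph{real} if it is fixed by $\dagger$.

An element of $\A_0$ has \emph{length at most $r$} if it is a linear combination of reduced words with at most $r$ letters. For \emph{algebraic} tensors, i.e.\ elements of $\A_0\ot\A_0^{op}$, we count the letters in both legs together. Multiplication by an element of length at most $r$ maps $\Hc_k$ into $\bigoplus_{|l-k|\le r}\Hc_l$. An element $y$ of $\A$ or of $\A\overline\ot\A^{op}$ is \emph{smooth} if
$$y=\sum_{r\ge0}y^{(r)},\qquad\sum_r(1+r)^m\|y^{(r)}\|<\infty\quad\text{for all }m,$$
with $y^{(r)}$ of length at most $r$. Smooth elements form $*$-algebras, and the algebra of smooth tensors is denoted by $\T$. A norm limit of elements of bounded length is smooth. So is the inverse of an invertible element $y$ of finite length, since $y^{-1}=cy^*\sum_k(1-cyy^*)^k$ for small $c>0$.

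Following \cite{V6}, define derivations $\partial_1,\partial_2:\A_0\to\A_0\ot\A_0^{op}$ by
$$\partial_jx=i(1\ot x-x\ot1)\quad(x\in\A_j),\qquad\partial_jx=0\quad(x\in\A_{3-j}),$$
and $\partial_j(xy)=(x\ot1)\partial_jy+(1\ot y)\partial_jx$. Then $\partial_j(y^*)=(\partial_jy)^\dagger$ and
\begin{equation}\label{eq:inner}
\partial_1y+\partial_2y=i(1\ot y-y\ot1).
\end{equation}
For a reduced word $y$, the tensor $\partial_jy$ is a sum over the ways of cutting $y$ in two, with coefficients in $\{0,\pm i\}$ which depend only on the algebras to which the letters belong. Consequently:
\begin{itemize}
\item[(C)] the norm of the component of $\partial_jy$ in $\Hc_k\ot\Hc_l$ is at most the norm of the component of $y$ in $\Hc_{k+l}$.
\end{itemize}
In particular $\|\partial_jy\|_2\le\|(N+1)^{1/2}y\|_2$, so $\partial_j$ extends to an $L^2$-valued derivation on smooth elements. For $\alpha=(\alpha_1,\alpha_2)\in\T^2$ we write
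$$\nabla y\cdot\alpha=(\partial_1y)\alpha_1+(\partial_2y)\alpha_2,\qquad\|\alpha\|=\|\alpha_1\|+\|\alpha_2\|.$$

\begin{lemm}\label{lem:div}
For $\alpha\in\T^2$ there is a unique $\zeta_\alpha\in L^2(\A)$ such that
\begin{equation}\label{eq:div}
\tau(\zeta_\alpha y)=(\tau\ot\tau)(\nabla y\cdot\alpha)\qquad\text{for all smooth }y\in\A.
\end{equation}
It is self-adjoint if $\alpha$ is real, and it lies in $\A_0$ if $\alpha$ is algebraic. If $\alpha_1,\alpha_2$ are algebraic and belong to $\bigoplus_{|k-l|\le r}\Hc_k\ot\Hc_l$, then
\begin{equation}\label{eq:band}
\|\zeta_\alpha\|_2\le\sqrt{r+1}\,(\|\alpha_1\|_2+\|\alpha_2\|_2).
\end{equation}
\end{lemm}
\begin{proof}
Let $c,d$ be reduced words. By the description of $\partial_j$ in terms of cuts, the functional $y\mapsto(\tau\ot\tau)((\partial_jy)(c\ot d))$ is a scalar multiple of $y\mapsto\tau(dcy)$. This gives $\zeta_\alpha$ for algebraic $\alpha$. Estimate \eqref{eq:band} follows from (C), because at most $r+1$ pairs $(k,l)$ with a given sum satisfy $|k-l|\le r$. The estimate applies to tensors of length at most $r$, so for smooth $\alpha$ we can put $\zeta_\alpha=\sum_r\zeta_{\alpha^{(r)}}$. Self-adjointness follows from $\partial_j(y^*)=(\partial_jy)^\dagger$.
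\end{proof}

Let $\Sb\in\widetilde\A_{sa}$ have smooth resolvents $R_\pm=(\pm i-\Sb)^{-1}$. For $\alpha\in\T^2$ and $\eta\in\T$ we write $D\Sb(\alpha)=\eta$ if
$$\nabla R_\pm\cdot\alpha=(R_\pm\ot R_\pm)\eta\qquad\text{for both signs.}$$
This defines a linear map on a subspace of $\T^2$. It satisfies $D\Sb(\alpha\beta)=D\Sb(\alpha)\beta$ for $\beta\in\T$, and $D\Sb(\alpha^\dagger)=D\Sb(\alpha)^\dagger$.

\begin{defi}\label{def:sub}
An element $\Sb\in\widetilde\A_{sa}$ is a \emph{submersion} if $R_\pm$ are smooth and
\begin{itemize}
\item[(S1)] $D\Sb(H)=1\ot1$ for some $H\in\T^2$;
\item[(S2)] for each $\eps>0$ there is $\alpha$ in the domain of $D\Sb$ with $\|\alpha_1-\alpha_2-1\ot1\|_4<\eps$.
\end{itemize}
\end{defi}

Replacing $H$ by $(H+H^\dagger)/2$, we always take $H$ real. If $\Sb\in\A_0$, then $D\Sb(\alpha)=\nabla\Sb\cdot\alpha$ for all $\alpha$, and (S2) is trivial. Such an $\Sb$ is a submersion as soon as
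\begin{equation}\label{eq:gamma}
\Gamma=\partial_1\Sb\,(\partial_1\Sb)^*+\partial_2\Sb\,(\partial_2\Sb)^*\quad\text{is invertible},
\end{equation}
since we may take $H_j=(\partial_j\Sb)^*\Gamma^{-1}$.

Let $\Rc$ be the non-unital algebra of functions on $\R$ generated by $(\pm i-s)^{-1}$. We identify a function $\varphi(s,t)$ with $\varphi(\Sb\ot1,1\ot\Sb)$ and put
$$\psi_\varphi(s,t)=i(t-s)\varphi(s,t).$$
If $\varphi\in\Rc\ot\Rc$, then $\psi_\varphi\in(\C+\Rc)\ot(\C+\Rc)\subset\T$, and \eqref{eq:inner} gives $D\Sb(\varphi,\varphi)=\psi_\varphi$. By the Leibniz rule,
\begin{equation}\label{eq:chain}
\nabla a(\Sb)\cdot\alpha=\frac{a(s)-a(t)}{s-t}\,D\Sb(\alpha),\qquad a\in\C+\Rc .
\end{equation}
Since $|t-s|\le|s+i||t+i|$, the Stone--Weierstrass theorem applied to $(s+i)(t+i)\varphi_0$ shows the following.
\begin{itemize}
\item[(A)] For $\varphi_0\in C_c(\R^2)$ there are $\varphi\in\Rc\ot\Rc$ such that $\varphi\to\varphi_0$ and $\psi_\varphi\to\psi_{\varphi_0}$ uniformly. They can be taken real-valued and symmetric if $\varphi_0$ is.
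\end{itemize}

\begin{lemm}\label{lem:vert}
Let $\Sb$ be a submersion and put $\xi=\zeta_H$.
\begin{itemize}
\item[(a)] The law of $\Sb$ has no atoms.
\item[(b)] If $\varphi\in\Rc\ot\Rc$ is real-valued and symmetric, then $\alpha=(\varphi,\varphi)-H\psi_\varphi$ is real, $D\Sb(\alpha)=0$ and $\zeta_\alpha=\psi_\varphi\#\xi$.
\item[(c)] For each $\eps>0$ there is a real $K\in\T^2$ such that $D\Sb(K)=0$ and $\|K_1-K_2-1\ot1\|_4<\eps$.
\end{itemize}
\end{lemm}
\begin{proof}
(a) Let $G$ be the Cauchy--Stieltjes transform of $\Sb$. By \eqref{eq:div} and \eqref{eq:chain}, the functions $\tau(\xi(\lambda-\Sb)^{-1})$ and $G(\lambda)^2$ have the same Taylor coefficients at $\lambda=i$. Hence $|G(\lambda)|^2\le\|\xi\|_2/\Im\lambda$ on $\C^+$, which excludes atoms.

(b) Only the last formula needs a proof. Put $\B=W^*(\Sb)$. The symmetry of $\varphi$ and \eqref{eq:inner} give $\zeta_{(\varphi,\varphi)}=0$. For $a,b\in(\C+\Rc)(\Sb)$ and smooth $y$,
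$$(a\ot b)\nabla y\cdot H=\nabla(ayb)\cdot H-(1\ot yb)\nabla a\cdot H-(ay\ot1)\nabla b\cdot H .$$
By \eqref{eq:chain}, $\nabla a\cdot H$ and $\nabla b\cdot H$ are finite sums of elementary tensors over $\B$. Applying $\tau\ot\tau$, we obtain $\zeta_{H(a\ot b)}-b\xi a\in\B$. As $\psi_\varphi$ is antisymmetric, it follows that $\zeta_\alpha-\psi_\varphi\#\xi\in\B$. Both terms are orthogonal to $\B$: the first by \eqref{eq:div}, \eqref{eq:chain} and $D\Sb(\alpha)=0$, the second because $\psi_\varphi(s,s)=0$. So they are equal.

(c) Take $\alpha$ from (S2) and let $\eta=D\Sb(\alpha)$. For $\varphi\in\Rc\ot\Rc$ put
$$K=\alpha-(\varphi,\varphi)\eta-H(1-\psi_\varphi)\eta .$$
Then $D\Sb(K)=0$ and $K_1-K_2=\alpha_1-\alpha_2-(H_1-H_2)(1-\psi_\varphi)\eta$. By (a), the constant $1$ is an $L^4$ limit of continuous functions with compact support off the diagonal. Hence, by (A), $\|1-\psi_\varphi\|_4$ can be made arbitrarily small. Finally replace $K$ by $(K+K^\dagger)/2$.
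\end{proof}

\subsection{Complementary facts}

Let $z$ be a standard semicircular element free from $\A$. The map $\eta\mapsto\eta\#z$ extends to an isometry from $L^2(\A\overline\ot\A^{op})$ into $L^2(\A*W^*(z))$. An automorphism of an algebra containing $\A$ is \emph{admissible} if on each of $\A_1$, $\A_2$ it agrees with conjugation by some unitary of that algebra. Admissible automorphisms form a group.

For algebraic $\alpha$ the following construction is that of \cite{VCyc,Sh09,ShS}.

\begin{lemm}\label{lem:flow}
Let $\alpha\in\T^2$ be real, and put
$$\delta y=(\nabla y\cdot\alpha)\#z\quad(y\in\A\text{ smooth}),\qquad\delta z=-\zeta_\alpha .$$
There is a one-parameter group $(\theta_t)$ of admissible automorphisms of $\A*W^*(z)$ such that $\frac{d}{dt}\theta_t(y)=\theta_t(\delta y)$ in $L^2$, for smooth $y\in\A$ and for $y=z$. In particular, if $D\Sb(\alpha)=0$, then $\theta_t$ fixes $W^*(\Sb)$ pointwise.
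\end{lemm}
\begin{proof}
\emph{Step 1: algebraic $\alpha$.} Now $\delta$ extends to a $*$-derivation of the algebra $\A_0\langle z\rangle$ into itself. We check that $\tau\circ\delta=0$. Extend $dy=\nabla y\cdot\alpha$ to a tensor-valued derivation of $\A_0\langle z\rangle$ by $dz=0$. The identity $(\tau\ot\tau)(dy)=\tau(\zeta_\alpha y)$ remains true, because by freeness both sides vanish on the words $x_0q_1x_1\cdots q_mx_m$ with $m\ge1$, centered polynomials $q_j$ in $z$, and $x_j\in\A_0$ centered for $0<j<m$. For a monomial $y=x_0zx_1\cdots zx_m$ let $y^\circ=\sum_{y=azb}ba$. We have $\tau(zy')=\sum_{y'=azb}\tau(a)\tau(b)$ for every monomial $y'$. Applying this to the letter $z$ inserted in $dy\#z$ gives $\tau(dy\#z)=(\tau\ot\tau)(dy^\circ)$. Thus $\tau(\delta y)=(\tau\ot\tau)(dy^\circ)-\tau(\zeta_\alpha y^\circ)=0$, and $\delta$ is skew-symmetric in $L^2$.

There are constants $C,r$ such that $\|\delta^ny\|\le C^nk(k+r)\cdots(k+(n-1)r)$ whenever $y$ is a product of $k$ contractions from $\A_1\cup\A_2\cup\C z$. So $\sum_nt^n\delta^ny/n!$ converges in norm for $|t|<1/(Cr)$ and defines a trace-preserving $*$-homomorphism. By Nelson's theorem \cite[Theorem X.39]{RS}, $\delta$ is essentially skew-adjoint, and this homomorphism is the restriction of the unitary $e^{t\bar\delta}$. Hence the unitaries $e^{t\bar\delta}$ restrict to automorphisms $\theta_t$. On $\A_j$ we have $\delta x=i[\alpha_j\#z,x]$. Therefore $\theta_t(x)=U_txU_t^*$ for $x\in\A_j$, where
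\begin{equation}\label{eq:U}
U_t'=i\theta_t(\alpha_j\#z)U_t,\qquad U_0=1 .
\end{equation}

\emph{Step 2: an estimate.} Let $\alpha$ have length at most $r$. We use the Fock decomposition $L^2(\A*W^*(z))=\bigoplus_m\F_m$, where $\F_m\cong L^2(\A)^{\ot(m+1)}$ (see \cite{Sh99}). The vector $x_0\ot\dots\ot x_m$ equals $x_0zx_1\cdots zx_m$ plus monomials of degrees $m-2,m-4,\dots$ in $z$. Thus $\delta$ maps such vectors into $\F_{m+1}\oplus\F_{m-1}\oplus\F_{m-3}\oplus\cdots$, and the first component is
$$\delta^+(x_0\ot\dots\ot x_m)=\sum_jx_0\ot\dots\ot dx_j\ot\dots\ot x_m .$$
Skew-symmetry forces $\delta=\delta^+-(\delta^+)^*$. Let $\Lambda=\sum_{j=0}^m(N_j+1)$ on $\F_m$, where $N_j$ is $N$ acting on the $j$-th leg. For $\omega\in\F_m$, by (C) and $\Lambda\ge m+1$,
$$\|\delta^+\omega\|_2\le\|\alpha\|\sum_j\|(N_j+1)^{1/2}\omega\|_2\le\|\alpha\|\sqrt{m+1}\,\|\Lambda^{1/2}\omega\|_2\le\|\alpha\|\|\Lambda\omega\|_2 .$$
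Moreover $\delta^+$ changes $\Lambda$ by at most $r+1$. If $E_k$ denotes the projection onto $\{\Lambda=k\}$, we conclude that
\begin{equation}\label{eq:blocks}
\|E_l\delta E_k\|\le(k+l)\|\alpha\|,\qquad E_l\delta E_k=0\quad\text{if }|k-l|>r+1 .
\end{equation}

\emph{Step 3: smooth $\alpha$.} Write $\alpha=\sum_r\alpha^{(r)}$ with real terms, and let $\delta_r$ be the corresponding derivations. By \eqref{eq:blocks}, $\delta=\sum_r\delta_r$ is a well-defined skew-symmetric operator on the algebraic span $\mathcal V$ of the ranges of the $E_k$. Let $\chi$ equal $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and be linear in between. Put $\chi_n=\chi(\Lambda/n)$. The block $E_l[\delta_r,\chi_n]E_k$ vanishes unless $|k-l|\le r+1$ and $\min(k,l)<2n$. Its norm is then at most $(4n+r+1)\|\alpha^{(r)}\|(r+1)/n$. Summing over the diagonals and over $r$, we get
$$\sup_n\|[\delta,\chi_n]\|\le\sum_r(2r+3)(r+1)(r+5)\|\alpha^{(r)}\|<\infty .$$
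The commutators tend to $0$ on $\mathcal V$, hence strongly. For $\omega$ in the domain of $\delta^*$ we have $\chi_n\omega\in\mathcal V$ and $\delta\chi_n\omega=-\chi_n\delta^*\omega+[\delta,\chi_n]\omega\to-\delta^*\omega$. So $\delta$ is essentially skew-adjoint on $\mathcal V$.

The partial sums of $\sum_r\delta_r$ converge to $\delta$ on the common core $\mathcal V$. Therefore their unitary groups converge strongly to $e^{t\bar\delta}$, by \cite[Theorems VIII.21 and VIII.25]{RS}. By Step 1 and (E), $e^{t\bar\delta}$ restricts to an embedding $\theta_t$, whose inverse is $\theta_{-t}$. Smooth elements lie in the domain of $\bar\delta$, with the stated value of $\delta y$, by (C). Finally, the $L^2$ distance between two solutions of equations of the form \eqref{eq:U} is at most the time integral of the $L^2$ distance between their coefficients. So the unitaries associated with the partial sums converge in $L^2$, and $\theta_t$ is admissible.
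\end{proof}

The last lemma supplies the long words needed for the argument adapted from \cite{OAI}.

\begin{lemm}\label{lem:words}
Let $u,v$ be free Haar unitaries. For $k\ge2$ put
$$P_1=v^{k},\qquad P_{j+1}=P_j\,u\,v^{k^{j+1}}\quad(1\le j<k),\qquad s_k=k^{-1/2}\sum_{j=1}^kP_j .$$
As $k\to\infty$, the moments of $s_ks_k^*$ converge to those of the free Poisson law with rate $1$ and jump size $1$.
\end{lemm}
\begin{proof}
The number $k^m\tau((s_ks_k^*)^m)$ counts the solutions of
$$P_{i_1}P_{j_1}^{-1}\cdots P_{i_m}P_{j_m}^{-1}=1$$
in the free group. The total exponent $B_j$ of $v$ in $P_j$ satisfies $B_{j+1}>kB_j$. So for $k\ge m$ the equation forces $(j_1,\dots,j_m)$ to be a permutation of $(i_1,\dots,i_m)$. Up to $O(k^{m-1})$ tuples, we may assume that the indices take $m$ distinct values $2\le l_1<\dots<l_m$ with gaps at least $2$.

Each of the positive words $y_1=P_{l_1}$ and $y_r=P_{l_{r-1}}^{-1}P_{l_r}$ contains at least two powers of $v$, and all these powers are different. In a reduced product of the $y_r^{\pm1}$, at most one pair $u^{-1}u$ cancels at each junction, and two powers of $v$ that meet merge into a nonzero power. Hence the $y_r$ are free generators, and so are $P_{l_1},\dots,P_{l_m}$. The equation then holds exactly when the pairing of equal indices is non-crossing. The limit is therefore the $m$-th Catalan number.
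\end{proof}

\section{The main results and their proofs}

The first theorem says that every pair of laws without atoms has a Bernstein--Lukacs property.

\begin{theo}\label{thm:main}
Let $\X,\Y$ be free self-adjoint random variables, possibly unbounded, whose laws $\mu,\nu$ have no atoms. Then there is a standard semicircular element $\Z$, free from $\X+\Y$, such that
$$W^*(\X,\Y)=W^*(\X+\Y,\Z).$$
Moreover, if $\mu',\nu'$ have no atoms and $\mu'\boxplus\nu'=\mu\boxplus\nu$, then $W^*(\X,\Y)$ is generated by free variables $\X',\Y'$ with laws $\mu',\nu'$ such that $\X'+\Y'=\X+\Y$.
\end{theo}

In the next two theorems the ambient algebra may be much larger than $W^*(\X,\Y)$. The condition on the laws is
\begin{equation}\label{eq:atoms}
\mu(\{a\})+\nu(\{b\})<1\qquad\text{for all }a,b\in\R .
\end{equation}
For free Poisson laws it says that the sum of the rates exceeds $1$, as in the free Lukacs property.

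\begin{theo}\label{thm:sum}
Let $\A_1,\A_2$ be diffuse tracial von Neumann algebras and $\A=\A_1*\A_2$. Let $\X$ and $\Y$ be self-adjoint operators affiliated with $\A_1$ and $\A_2$, whose laws satisfy \eqref{eq:atoms}. Then $W^*(\X+\Y)$ is diffuse and
$$\A=W^*(\X+\Y)*\Cc$$
for a subalgebra $\Cc$ isomorphic to $\A$.
\end{theo}

\begin{theo}\label{thm:prod}
In the setting of Theorem \ref{thm:sum}, suppose that $\X$ and $\Y$ are bounded with bounded inverses and that $\X$ is positive. Then the conclusion of Theorem \ref{thm:sum} holds with $\X^{1/2}\Y\X^{1/2}$ in place of $\X+\Y$. If the laws have no atoms, the same is true of the first assertion of Theorem \ref{thm:main}.
\end{theo}

Splitting a family of summands into two groups, we obtain from Theorem \ref{thm:sum} the answer to the question in \cite[Remark 1.4]{BP}.

\begin{coro}\label{cor:BP}
Let $(\A_j)_{j\in J}$ be tracial von Neumann algebras, let $s_j\in\A_j$ be standard semicircular, and let $(t_j)$ be a square summable real family with at least two nonzero entries. Then $W^*(\sum_jt_js_j)$ is freely complemented in $*_{j\in J}\A_j$.
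\end{coro}

All of this follows from two theorems on submersions. They apply in particular to every self-adjoint $\Sb\in\A_0$ satisfying \eqref{eq:gamma}.

\begin{theo}\label{thm:stable}
Let $\Sb$ be a submersion affiliated with $\A=\A_1*\A_2$, and let $\B=W^*(\Sb)$. Then $\A*\LF=\B*\Cc$ for a subalgebra $\Cc$ isomorphic to $\A*\LF$.
\end{theo}

\begin{theo}\label{thm:absorb}
If in addition $\A_1$ and $\A_2$ are diffuse, there is an isomorphism $\A\to\A*\LF$ fixing $\B$ pointwise. Consequently $\A=\B*\Cc$ for a subalgebra $\Cc$ isomorphic to $\A$.
\end{theo}

\begin{Rem}
Equality cannot be allowed in \eqref{eq:atoms}. If $\X,\Y$ are projections of trace $1/2$, then $W^*(\X+\Y)$ is diffuse and is properly contained in the amenable algebra $W^*(\X,\Y)$. By \cite{Popa} it is not freely complemented.

The proof of Theorem \ref{thm:sum} shows that $\X+\Y$ is a submersion under \eqref{eq:atoms} alone. So for laws with atoms satisfying \eqref{eq:atoms}, the algebra $W^*(\X+\Y)$ is freely complemented in $W^*(\X,\Y)*\LF$. We do not know whether $\LF$ can always be removed in this case.
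\end{Rem}

We prove the theorems in the order in which they are stated. The last two proofs use only Section 2. In them, $\U$ denotes the union of the unit balls of $\A_1$ and $\A_2$. Our estimates are uniform on $\U$, which is why no separability is needed.

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}
The algebras $W^*(\X)$ and $W^*(\Y)$ are isomorphic to $L^\infty[0,1]$. By Theorem \ref{thm:sum},
$$W^*(\X,\Y)=W^*(\X+\Y)*\Cc,\qquad W^*(\X+\Y)\cong L^\infty[0,1],\qquad\Cc\cong L(\mathbb F_2).$$
The same holds for any other free pair $\X',\Y'$ without atoms. So every isomorphism $W^*(\X'+\Y')\to W^*(\X+\Y)$ extends to an isomorphism $W^*(\X',\Y')\to W^*(\X,\Y)$. For the first assertion, take $\X',\Y'$ standard semicircular and let $\Z$ be the image of $(\X'-\Y')/\sqrt2$. For the second, extend the isomorphism which sends $\X'+\Y'$ to $\X+\Y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sum}}
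\begin{proof}
By Lemma \ref{lem:vert}(a) and Theorem \ref{thm:absorb}, it suffices to show that $\Sb=\X+\Y$ is a submersion.

We begin with an observation. Let $F_j\in\A_j\ot\A^{op}$ be projections such that $(\tau\ot\mathrm{id})(F_j)\le c_j$, where $c_1+c_2<1$. Then
\begin{equation}\label{eq:gap}
2-F_1-F_2\quad\text{is invertible.}
\end{equation}
Indeed, let $e$ be the projection of $L^2(\A)$ onto the closed span of the reduced words beginning in $\A_1$. Then $(1-e)x(1-e)=\tau(x)(1-e)$ for $x\in\A_1$, and $exe=\tau(x)e$ for $x\in\A_2$. Hence $\|((1-e)\ot1)F_1\|^2\le c_1$ and $\|(e\ot1)F_2\|^2\le c_2$. If \eqref{eq:gap} failed, there would be unit vectors $\omega_n$ with $F_j\omega_n-\omega_n\to0$ for $j=1,2$. This would give
$$1=\|((1-e)\ot1)\omega_n\|^2+\|(e\ot1)\omega_n\|^2\le c_1+c_2+o(1),$$
which is impossible.

\emph{The resolvents.} Fix $\lambda=\pm i$ and put
$$R=(\lambda-\Sb)^{-1},\qquad r_1=(\lambda/2-\X)^{-1},\qquad r_2=(\lambda/2-\Y)^{-1},\qquad V=r_1+r_2 .$$
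Let $p$ and $q$ be the spectral projections of $\X$ and $\Y$ for a large interval $[-C,C]$. By \eqref{eq:gap}, applied to $(1-p)\ot1$ and $(1-q)\ot1$, the operator $p+q$ is invertible. Since $\mp\Im V$ dominates a positive multiple of $p+q$, the operator $V$ is invertible, and $V^{-1}$ is smooth. In the algebra of affiliated operators, $V=r_1(\lambda-\Sb)r_2=r_2(\lambda-\Sb)r_1$. Therefore
$$R=r_2V^{-1}r_1=r_1V^{-1}r_2=r_2-r_2V^{-1}r_2 .$$
Thus $R$ is smooth and $\partial_1R=(r_2V^{-1}\ot V^{-1}r_2)\partial_1r_1$.

Suppose that $\rho$ and $\eta=i(t-s)\rho$ are bounded functions which give smooth tensors when evaluated at $(\X\ot1,1\ot\X)$. Then $(\partial_1r_1)\rho=(r_1\ot r_1)\eta$, whence $(\partial_1R)\rho=(R\ot R)\eta$. In other words,
\begin{equation}\label{eq:DS}
D\Sb(\rho,0)=\eta .
\end{equation}
The same holds for $(0,\rho)$ and functions of $\Y$. In particular $(p\ot p,0)$ is in the domain of $D\Sb$, and letting $C\to\infty$ gives (S2).

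\emph{Condition} (S1). Choose $c_1>\max_a\mu(\{a\})$ and $c_2>\max_b\nu(\{b\})$ with $c_1+c_2<1$. Divide $\R$ into two half-lines and finitely many short intervals of positive length, so that any three consecutive pieces have total $\mu$-measure at most $c_1$. Call the pieces $I_1,\dots,I_m$, in increasing order, and put
$$F_1=\sum_{|j-l|\le1}1_{I_j}(\X)\ot1_{I_l}(\X).$$
Then $(\tau\ot\mathrm{id})(F_1)\le c_1$. Let $\rho_1(s,t)=1/(i(t-s))$ on the rectangles $I_j\times I_l$ with $|j-l|\ge2$, and let $\rho_1=0$ elsewhere. On each of these rectangles $\rho_1$ extends continuously to the closure in $[-\infty,\infty]^2$. So $\rho_1(\X\ot1,1\ot\X)$ is a norm limit of tensors of length at most $2$, and it is smooth. Define $F_2$ and $\rho_2$ in the same way from $\Y$. By \eqref{eq:DS}, $D\Sb(\rho_1,\rho_2)=2-F_1-F_2$. By \eqref{eq:gap}, we can take $H=(\rho_1,\rho_2)(2-F_1-F_2)^{-1}$.
\end{proof}

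\subsection{Proof of Theorem \ref{thm:prod}}
\begin{proof}
Here $\Sb=\X^{1/2}\Y\X^{1/2}\in\A_0$. We show that the right ideal $\mathcal J=\{\nabla\Sb\cdot\alpha:\alpha\in\T^2\}$ of $\T$ contains $1\ot1$. Put $\Xi=\X^{1/2}\ot\X^{1/2}$, $x=\partial_1\X$ and $y=\partial_2\Y$. Then $\mathcal J$ contains $\partial_2\Sb=\Xi y$. By \eqref{eq:inner} it also contains
$$i(1\ot\Sb-\Sb\ot1)\Xi=i\,\Xi(1\ot\X\Y-\Y\X\ot1)=\Xi(1\ot\Y)x+\Xi y(\X\ot1).$$
Hence $\mathcal J$ contains $\Xi(1\ot\Y)x$ and $\Xi(1\ot\Y)y=\Xi y(1\ot\Y)$. The previous proof gives $H_1,H_2\in\T$ with $xH_1+yH_2=1\ot1$. So $\mathcal J$ contains $\Xi(1\ot\Y)$, which is invertible in $\T$.

Thus $\Sb$ is a submersion, and Lemma \ref{lem:vert}(a) and Theorem \ref{thm:absorb} apply. The last assertion follows by comparison with a sum of two free semicircular elements, as in the proof of Theorem \ref{thm:main}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stable}}
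\begin{proof}
The law of $\Sb$ has no atoms. For each $n$ divide $\R$ into consecutive intervals $I_1,\dots,I_n$ of measure $1/n$ for this law. Let $\D_n\subset\B$ be spanned by the projections $p_j=1_{I_j}(\Sb)$, and put $h_n=\sqrt n\sum_jp_jzp_j$. By (H3), $h_n$ is standard semicircular.

\medskip
\emph{Step 1. For each $\eps>0$ there is a Haar map $g$ with the following property. For all large $n$ there is an admissible automorphism $\theta$ of $\A*W^*(z)$ which fixes $\B$ pointwise and satisfies}
\begin{equation}\label{eq:rot}
\|\theta(x)-g(h_n)\,x\,g(h_n)^*\|_2<\eps\qquad(x\in\U).
\end{equation}

Choose $T$ and $g$ as in \eqref{eq:haar}, with $\eps/4$. Choose $\gamma>0$ with $2T(2+T+\|H\|)\gamma<\eps/2$. There is a constant $L$ such that, for all large $n$, at most $\gamma^2n$ of the intervals are longer than $L/n$. Indeed, if $[-C,C]$ has measure at least $1-\gamma^2/4$, then at most $\gamma^2n/4+2$ intervals are not contained in it, and at most $2Cn/L$ of the others are longer than $L/n$. Let $J$ be the set of indices of the intervals of length at most $L/n$. For $j\in J$ take a continuous function $0\le e_j\le1$, supported in $I_j$ and close to $1_{I_j}$ in $L^2$. We can arrange that $\varphi_0=\sqrt n\sum_{j\in J}e_j\ot e_j$ satisfies
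$$\|\varphi_0\#z-h_n\|_2<2\gamma,\qquad|\psi_{\varphi_0}|\le L/\sqrt n,\qquad|\varphi_0\psi_{\varphi_0}|\le L\,1_{\{0<|s-t|\le L/n\}} .$$
Let $m_\xi$ be the joint spectral measure of the vector $\xi=\zeta_H$ for left and right multiplication by $\Sb$. It is a finite measure on $\R^2$ which does not depend on $n$. Therefore
$$\|(\varphi_0\psi_{\varphi_0})\#\xi\|_2^2\le L^2\,m_\xi\{0<|s-t|\le L/n\}\longrightarrow0 .$$
By (A), for all large $n$ there is a real-valued symmetric $\varphi\in\Rc\ot\Rc$ such that, with $h=\varphi\#z$,
\begin{equation}\label{eq:three}
\|h-h_n\|_2<2\gamma,\qquad\|\psi_\varphi\|<\gamma,\qquad\|(\varphi\psi_\varphi)\#\xi\|_2<\gamma .
\end{equation}

Let $(\theta_t)$ be the flow of $\alpha=(\varphi,\varphi)-H\psi_\varphi$. By Lemmas \ref{lem:vert}(b) and \ref{lem:flow} it fixes $\B$. Hence $\theta_t(h)=\varphi\#\theta_t(z)$, and
$$\frac d{dt}\theta_t(h)=-\theta_t(\varphi\#\zeta_\alpha)=-\theta_t\big((\varphi\psi_\varphi)\#\xi\big).$$
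So $\|\theta_t(h)-h_n\|_2\le(2+T)\gamma$ for $0\le t\le T$. For $x\in\U$ we have
$$\delta x=i[h,x]-\big((\nabla x\cdot H)\psi_\varphi\big)\#z,$$
and by \eqref{eq:three} the last term has $L^2$ norm at most $2\|H\|\gamma$. Consequently
$$\Big\|\frac d{dt}\theta_t(x)-i[h_n,\theta_t(x)]\Big\|_2\le2(2+T+\|H\|)\gamma .$$
Integrating the derivative of $e^{-ith_n}\theta_t(x)e^{ith_n}$, we obtain $\|\theta_T(x)-e^{iTh_n}xe^{-iTh_n}\|_2<\eps/2$. By the choice of $g$, \eqref{eq:rot} holds for $\theta=\theta_T$.

\medskip
\emph{Step 2: an inductive system.} Write $\A*\LF$ as $\Q=\A*\LF_1*\LF_2*\cdots$ with $\LF_k\cong\LF$, and put $\Q_k=\A*\LF_1*\dots*\LF_k$. Suppose that we are given Haar maps $g_k$ and integers $n_k$, where $n_1=1$ and $n_k$ divides $n_{k+1}$. Let $w_k=g_k(h_{n_k})$, where $h_{n_k}$ is formed from the first generator of $\LF_k$. Put
$$\Pc_k=W^*(\B,w_k\A w_k^*)\subset\A*\LF_k,\qquad\N_k=\Pc_k*\LF_1*\dots*\LF_{k-1}\subset\Q_k .$$
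By (H2), $\Pc_k$ is the free product of $\B$ and $w_k\A w_k^*$ over $\D_{n_k}$. In particular $\N_1=\B*w_1\A w_1^*$.

Let $\kappa_k:\Q_k\to\N_{k+1}$ be the embedding given by $x\mapsto w_{k+1}xw_{k+1}^*$ on $\A$ and by the identity on $\LF_1,\dots,\LF_k$. It fixes $\D_{n_k}$, and hence $w_k$. Apply Lemma \ref{lem:ext} to $\D_{n_k}\subset\D_{n_{k+1}}$, the algebra $\Pc_{k+1}*\LF_k$ and the unitary $w_k$. We obtain an embedding $\iota_k:\N_k\to\N_{k+1}$ which is the identity on $\B,\LF_1,\dots,\LF_{k-1}$ and satisfies
$$\iota_k(w_kxw_k^*)=w_k\kappa_k(x)w_k^*\qquad(x\in\A).$$
The lemma also gives $\N_{k+1}=\iota_k(\N_k)*\LF_k'$ with $\LF'_k\cong\LF$. Hence the tracial inductive limit of $(\N_k,\iota_k)$ is
\begin{equation}\label{eq:limit}
\N_\infty=\B*w_1\A w_1^**\LF_1'*\LF_2'*\cdots .
\end{equation}
It remains to choose $n_k$ and $g_k$ so that $\N_\infty$ is isomorphic to $\Q$ by a map fixing $\B$.

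\medskip
\emph{Step 3: the isomorphism.} Enumerate the semicircular generators of all the $\LF_j$ as $y_1,y_2,\dots$, with $y_k\in\Q_k$. We construct inductively $n_k$, $g_k$, admissible automorphisms $\sigma_k$ of $\A*\LF_k$ fixing $\B$, and sets $\Omega_k\subset\N_k$. Each $\Omega_k$ will be contained in a finite union of sets $a\,w_k\U w_k^*\,b$ with $a,b\in\N_k$; finite sets have this property, since $1\in\U$. We extend $\sigma_k$ to $\Q$ by the identity on the other $\LF_j$ and put $\Theta_k=\sigma_k\circ\dots\circ\sigma_1$. We start with any $g_1$, with $\sigma_1=\mathrm{id}$ and with $\Omega_1=w_1\U w_1^*\cup\{R_+\}$.

Suppose that the first $k$ stages are complete. The set $\Phi_k=\Theta_k(\U\cup\{y_1,\dots,y_k\})$ is contained in a finite union of sets $a\U b$ with $a,b\in\Q_k$, because $\Theta_k$ is admissible on $\Q_k$. Take $g_{k+1}$, a multiple $n_{k+1}$ of $n_k$, and $\sigma_{k+1}$ from Step 1, with $z$ the first generator of $\LF_{k+1}$. As $\eps\to0$, the difference $\sigma_{k+1}-\kappa_k$ tends to $0$ uniformly on $\U$, and it vanishes on $\LF_1,\dots,\LF_k$. Since $\sigma_{k+1}$ fixes $w_k$, the difference $\sigma_{k+1}-\iota_k$ tends to $0$ uniformly on $w_k\U w_k^*$, and it vanishes on $\B,\LF_1,\dots,\LF_{k-1}$. By (E), both differences tend to $0$ pointwise on their domains. So for small $\eps$,
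\begin{equation}\label{eq:close}
\begin{aligned}
\|\sigma_{k+1}(y)-\iota_k(y)\|_2&\le2^{-k}\qquad(y\in\Omega_k),\\
\|\sigma_{k+1}(y)-\kappa_k(y)\|_2&\le2^{-k}\qquad(y\in\Phi_k).
\end{aligned}
\end{equation}
Fix such a choice and put
$$\Omega_{k+1}=\iota_k(\Omega_k)\cup\kappa_k(\Phi_k)\cup w_{k+1}\U w_{k+1}^*\cup\{y_1,\dots,y_k\}.$$

Let $\pi_k:\N_k\to\Q$ be the restriction of $\Theta_k^{-1}$. It fixes $\B$. By \eqref{eq:close},
$$\|\pi_{k+1}(\iota_k(y))-\pi_k(y)\|_2\le2^{-k}\qquad(y\in\Omega_k).$$
Viewed in $\N_\infty$, the sets $\Omega_k$ increase, and their union contains generators of every $\N_k$. By (E), the maps $\pi_k$ converge to an embedding $\pi:\N_\infty\to\Q$ fixing $\B$. For $y\in\U\cup\{y_1,\dots,y_k\}$, the element $y'=\kappa_k(\Theta_k(y))$ lies in $\Omega_{k+1}$, and $\|\pi_{k+1}(y')-y\|_2\le2^{-k}$ by \eqref{eq:close}. Hence $\|\pi(y')-y\|_2\le2^{1-k}$. The range of $\pi$ is a von Neumann subalgebra, so it contains $\U$ and all the $y_j$. Thus $\pi$ is onto, and the theorem follows from \eqref{eq:limit}.
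\end{proof}

\subsection{Proof of Theorem \ref{thm:absorb}}
\begin{proof}
\emph{Step 1. Let $c$ be a Haar unitary generating $W^*(z)$ and let $\eps>0$. There are a unitary $f\in\A$ and an admissible automorphism $\sigma$ of $\A*W^*(z)$, fixing $\B$ pointwise, such that}
\begin{equation}\label{eq:absorb}
\|\sigma(f)-c\|_2<\eps,\qquad\|\sigma(x)-x\|_2<\eps\quad(x\in\U).
\end{equation}

Choose $T$ and $g$ as in \eqref{eq:haar}, with $\eps/2$, and choose $\gamma>0$ with $T(3+T)\gamma<\eps/2$. By diffuseness there are Haar unitaries $u\in\A_1$ and $v\in\A_2$. They generate a free group, and $\Delta(a)=a\ot a^{-1}$ extends to a trace-preserving $*$-homomorphism from its group algebra into $\T$. The range of $\Delta$ lies in $\bigoplus_l\Hc_l\ot\Hc_l$, and elements with real coefficients are mapped to real tensors. In the notation of Lemma \ref{lem:words} put $f_k=P_ku$. The letters $u$ of this word are preceded by $P_1,\dots,P_k$, so
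\begin{equation}\label{eq:fox}
\partial_1f_k=i\sqrt k\,(1\ot f_k)\,\Delta(s_k)\,\Delta(1-u).
\end{equation}

We make three choices, none of which depends on $k$. First, the limit law in Lemma \ref{lem:words} has compact support and no atom at $0$. So there is a real polynomial $q$ such that $t_k=s_k^*q(s_ks_k^*)$ satisfies $\|s_kt_k-1\|_2<\gamma$ for large $k$. By the same lemma, $C=\sup_k\|s_k\|_8\|t_k\|_8$ is finite. Second, the real polynomial $p$ defined by $(1-u)p(u)=1-(1+u+\dots+u^{l-1})/l$ satisfies $C\|(1-u)p(u)-1\|_4<\gamma$ if $l$ is large. Third, Lemma \ref{lem:vert}(c) gives a real $K\in\T^2$ with $D\Sb(K)=0$ such that
$$E=\Delta(1-u)(K_1-K_2)\Delta(p(u))-1\ot1\qquad\text{satisfies}\qquad C\|E\|_4<\gamma .$$

Now put
$$\beta_k=k^{-1/2}\Delta(p(u)t_k),\qquad\alpha=K\beta_k .$$
Then $\alpha$ is real, $D\Sb(\alpha)=0$, and $\|\beta_k\|_2\to0$. Let $\delta$ and $(\theta_t)$ be given by Lemma \ref{lem:flow}. For $x\in\U$ we have $\|\delta x\|_2\le2\|K\|\|\beta_k\|_2$. Write $K=\sum_rK^{(r)}$ as in the definition of smoothness. The entries of $K^{(r)}\beta_k$ lie in $\bigoplus_{|l-l'|\le r}\Hc_l\ot\Hc_{l'}$, so by \eqref{eq:band}
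$$\|\delta z\|_2\le\|\beta_k\|_2\sum_r\sqrt{r+1}\,\|K^{(r)}\| .$$
Finally, \eqref{eq:inner} and \eqref{eq:fox} give
\begin{align*}
\nabla f_k\cdot\alpha&=(\partial_1f_k)(K_1-K_2)\beta_k+i(1\ot f_k-f_k\ot1)K_2\beta_k\\
&=i(1\ot f_k)\big(\Delta(s_kt_k)+\Delta(s_k)E\Delta(t_k)\big)+i(1\ot f_k-f_k\ot1)K_2\beta_k .
\end{align*}
By H\"older's inequality, $\|\Delta(s_k)E\Delta(t_k)\|_2<\gamma$. So for large $k$, with $f=f_k$,
$$\|\delta x\|_2<\gamma\quad(x\in\U),\qquad\|\delta z\|_2<\gamma,\qquad\|\delta f-izf\|_2<3\gamma .$$
For $0\le t\le T$ the flow therefore moves $z$ and the elements of $\U$ by at most $T\gamma$, and $\|\frac d{dt}\theta_t(f)-iz\theta_t(f)\|_2\le(3+T)\gamma$. Integrating the derivative of $e^{-itz}\theta_t(f)$ and using the choice of $g$, we obtain
$$\|\theta_T(f)-g(z)f\|_2<\eps .$$
By (H1) with $\D=\C$, there is an automorphism $\lambda$ of $\A*W^*(z)$ which fixes $\A$ and sends $g(z)$ to $cf^*$. Then $\sigma=\lambda\circ\theta_T$ satisfies \eqref{eq:absorb}.

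\medskip
\emph{Step 2. Let $F$ be a finite set of contractions in $\Q=\A*\LF$ and let $\eps>0$. There is an admissible automorphism $\sigma$ of $\Q$ which fixes $\B$, moves the elements of $\U$ by less than $\eps$, and is such that each element of $F$ is within $\eps$ of $\sigma(a)$ for some contraction $a\in\A$.} Here and below distances are taken in $L^2$.

Let $c_1,c_2,\dots$ be free Haar unitaries generating $\LF$, and fix $m$. Apply Step 1 successively to $c_1,\dots,c_m$, obtaining $f_j$ and $\sigma_j$, and extend $\sigma_j$ by the identity on the other generators. By (E), the tolerance at stage $j$ can be taken so small that $\sigma_j$ also moves $f_1,\dots,f_{j-1}$ arbitrarily little. Then $\sigma=\sigma_1\circ\dots\circ\sigma_m$ is arbitrarily close to the identity on $\U$, and $\sigma(f_j)$ is arbitrarily close to $c_j$ for $j\le m$. Hence any given $*$-polynomials in elements of $\U$ and in the $c_j$ can be brought arbitrarily close to $\sigma(\A)$. By density, the same holds for $F$. The conditional expectation onto $\sigma(\A)$ provides approximants which are contractions.

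\medskip
\emph{Step 3: the isomorphism.} We construct admissible automorphisms $\Sigma_k$ of $\Q$ fixing $\B$, and increasing sets $\Omega_k\subset\A$, each contained in a finite union of sets $a\U b$ with $a,b\in\A$. Start with $\Sigma_1=\mathrm{id}$ and $\Omega_1=\U$.

Given $\Sigma_k$, let $U_j\in\Q$ be unitaries with $\Sigma_k^{-1}(x)=U_jxU_j^*$ for $x\in\A_j$. By Step 2 and (E), there are an admissible $\sigma$ fixing $\B$ and contractions $a_1,a_2,b_1,\dots,b_k\in\A$ such that $\sigma$ moves $\Omega_k$ by at most $2^{-k}$ and
$$\|\sigma(a_j)-U_j\|_2\le2^{-k},\qquad\|\sigma(b_l)-\Sigma_k^{-1}(c_l)\|_2\le2^{-k}.$$
Put $\Sigma_{k+1}=\Sigma_k\circ\sigma$ and
$$\Omega_{k+1}=\Omega_k\cup a_1\U a_1^*\cup a_2\U a_2^*\cup\{b_1,\dots,b_k\}.$$
Then $\Sigma_{k+1}$ and $\Sigma_k$ differ by at most $2^{-k}$ on $\Omega_k$. By (E), the restrictions of the $\Sigma_k$ to $\A$ converge to an embedding $\pi:\A\to\Q$ fixing $\B$, which differs from $\Sigma_{k+1}$ by at most $2^{-k}$ on $\Omega_{k+1}$. For the elements chosen at stage $k$ and for any contraction $x\in\A_j$ we get
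$$\|\pi(a_jxa_j^*)-x\|_2\le4\cdot2^{-k},\qquad\|\pi(b_l)-c_l\|_2\le2\cdot2^{-k}.$$
So the range of $\pi$ contains $\A_1$, $\A_2$ and all the $c_l$, and $\pi$ is an isomorphism.

Applying $\pi^{-1}$ to the decomposition in Theorem \ref{thm:stable}, we obtain $\A=\B*\Cc$ with $\Cc\cong\A*\LF\cong\A$.
\end{proof}

\end{document}
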